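\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\Res}{Res}

\title{The effective cone of the universal curve in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the effective cone and the ample cone of the universal curve $\M_{g,1}$ over the moduli space of smooth curves, for all sufficiently large $g$. A class $a\psi-b\lambda$ with $a>0$ is effective if and only if it is ample, if and only if $g(g-1)b<3a$. We also compute the Hodge integrals against powers of the theta divisor that the proof requires.
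\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the divisor theory of the universal curve $\pi:\M_{g,1}\to\M_g$ over the moduli space of smooth curves. For $g\geq 3$, the cotangent class $\psi$ and the Hodge class $\lambda$ form a basis of its rational Picard group, cf. \cite{AC}. The basic problem is the following:

\emph{Find the pairs $(a,b)$ for which the class $a\psi-b\lambda$ is effective on $\M_{g,1}$, and the pairs for which it is ample.}

For this problem one can consult Harris and Morrison \cite[6.D]{HM}. We solve it for all sufficiently large $g$.

The Weierstrass divisor has class $\binom{g+1}{2}\psi-\lambda$, cf. \cite{Cu}. The Hodge index theorem shows that $g(g-1)\psi-3\lambda$ is non-negative on complete curves, and pulling back theta divisors gives effective classes arbitrarily close to this ray, cf. \cite{HM} and \cite{Ha}. In the other direction, multiplying an effective class by $g(g-1)\psi-3\lambda$ and applying $\pi_*$ gives $g(g-1)b\leq 3(2g-1)a$. These elementary bounds for $b/a$ differ by a factor of $2g-1$. See \cite{Far}, \cite{Mu} and the survey \cite{Ch} for effective divisors on $\Mb_{g,1}$. For $\Mb_g$, Bakker and Grushevsky \cite{BG} recently found the order of magnitude of the minimal slope.

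Let us introduce the classes that we use. A \emph{weight vector} on $\Mb_{i,n}$ is a vector $x=(x_j)\in\mathbb Q^n$ with $\sum x_j=2i-2+n$. Let $\delta$ be the total boundary and let $\kappa=12\lambda-\delta+\sum\psi_j$, which is ample. For a set $S$ of at least two marked points, let $\delta_S$ be the divisor of curves with a rational tail marked by $S$, and put $x_S=\sum_{j\in S}x_j-|S|+1$. Define
$$\Theta_x=\sum_j x_j^2\psi_j-\kappa,\qquad \theta_x=\frac12\Big(\Theta_x-\sum_S x_S^2\delta_S\Big).$$
On $\M_{g,1}$ the only weight is $2g-1$, and $\Theta_{2g-1}=4g(g-1)\psi-12\lambda$.

Suppose $i\geq 2$ and label the points by $0,\ldots,r$. Write $x=(x_0,-y_1,\ldots,-y_r)$ and $Y=y_1+\cdots+y_r+r-1$, so that $x_0=2i+Y$. For a class $\alpha$ of codimension $r-1$, define
$$\la\alpha\ra=\la\alpha\ra_{y_1,\ldots,y_r}=\frac{(2i)!}{|B_{2i}|}\int_{\Mb_{i,r+1}}\lambda_i\lambda_{i-1}\frac{\theta_x^i}{i!}\,\alpha,$$
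where $B_{2i}$ is the Bernoulli number. Finally, define polynomials
$$p(y)=p_0(y)=\prod_{j=1}^{2i-1}(y+j),\qquad p_k(y)=\int_{-1}^y p_{k-1},$$
$$\Lambda(y)=(2i+y)p_1(y),\qquad q(y)=\Lambda(y)-p_2(y).$$
Our first result gives the intersection numbers that enter the proof.

\begin{theorem}\label{numbers}
For $r=1,2,3$ respectively, we have
$$\la 1\ra_{y_1}=p_1(y_1),$$
$$x_0\la\psi_0\ra_{y_1,y_2}=p_2(Y)+q(y_1)+q(y_2),$$
$$x_0^2\la\psi_0^2\ra_{y_1,y_2,y_3}=2p_3(Y)+\sum_{l=1}^3\Big(x_0q(y_l)+\int_{y_l}^{Y-1-y_l}q\Big).$$
\end{theorem}

The main result says that the Hodge index class spans the edge of both cones.

\begin{theorem}\label{cone}
There is a constant $g_0$ such that for $g\geq g_0$ and rational numbers $a\neq0$ and $b$, the following are equivalent:

(i) $a\psi-b\lambda$ is effective on $\M_{g,1}$;

(ii) $a\psi-b\lambda$ is ample on $\M_{g,1}$;

(iii) $a>0$ and $g(g-1)b<3a$.

\noindent The remaining effective classes are the non-negative multiples of $\lambda$, which are not ample.
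\end{theorem}

\begin{corollary}\label{multi}
For $g\geq g_0$, every effective divisor on $\M_{g,1}$ that dominates $\M_g$ is ample. The ring $\bigoplus_{a,b\in\mathbb Z}H^0(\M_{g,1},a\psi-b\lambda)$ is not finitely generated.
\end{corollary}

\begin{corollary}\label{facet}
For $g\geq g_0$, every effective class $a\psi-b\lambda-\sum b_j\delta_j$ on $\Mb_{g,1}$ satisfies $g(g-1)b\leq 3a$, whatever the signs of the $b_j$. This inequality defines a facet of the pseudo-effective cone.
\end{corollary}

Here is the idea of the proof. Consider one-parameter families of pointed curves $(C,P)$ along which $K_C-(2g-2)P$ is torsion. They are Zariski dense in $\M_{g,1}$, and the degree of $\Theta_{2g-1}$ on them comes entirely from the singular fibers. A section that violates (iii) must therefore have poles at the boundary. We measure the poles by a function on tropical curves and show by a maximum principle that there are none, in analogy with Koecher's principle for Siegel modular forms. In the maximum principle, modular curves give a definite gain. Theorem~\ref{numbers} is used to show that the gain exceeds the losses once $\log g$ is large.

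Several ingredients come from earlier work. Pandharipande \cite{P} used products of nef classes, evaluated by Hodge integrals, as moving curves. The description of local heights by electrical networks is standard, cf. \cite{Z}. Relation \eqref{eta} below is a case of the formula for $\psi$-classes on double ramification cycles, cf. \cite{BSSZ} and \cite{CSS}. Blot, Rossi and Sauvaget \cite{BRS} applied Faber's formula to integrals closely related to those of Theorem~\ref{numbers}.

Section 2 contains the proof of Theorem~\ref{numbers}. Pole orders are defined in section 3, and in section 4 we bound them using moving curves. Theorem~\ref{cone} and its corollaries are proved in section 5. The ground field is $\mathbb C$ and moduli spaces are stacks. A class is effective if a positive multiple has a non-zero section. It is ample if a positive multiple descends to an ample line bundle on the coarse space.

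\section{Intersection numbers}

This section is devoted to Theorem~\ref{numbers}. We need two known facts. First, $\lambda_i\lambda_{i-1}$ vanishes on the complement of the locus $\M^{rt}_{i,n}$ of curves with rational tails, and
\begin{equation}\label{faber}
\int_{\Mb_{i,n}}\lambda_i\lambda_{i-1}\prod_j\psi_j^{k_j}=\frac{(2i+n-3)!}{\prod_j(2k_j-1)!!}\cdot\frac{|B_{2i}|}{2^{2i-1}(2i)!}
\end{equation}
when $\sum k_j=i+n-2$ and all $k_j>0$, cf. \cite{Fab}, \cite{GP} and \cite{BS}. By the string equation, \eqref{faber} remains true if one $k_j$ is zero, with $(-1)!!=1$.

Second, let $\vartheta$ be the class of the symmetric theta divisor on the universal abelian variety of dimension $i$, trivialized along the zero section. Multiplication by $k$ pulls it back to $k^2\vartheta$, and $\vartheta^{i+1}=0$ in the rational Chow ring, cf. \cite{DM}. Since $\vartheta+c\lambda$ is ample for $c\gg0$, pulling back shows that $\vartheta+c\lambda$ is ample for every rational $c>0$. Put
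$$\xi_x=K_C+\sum_j(1-x_j)P_j.$$
An integral multiple $k\xi_x$ defines a morphism from $\M^{rt}_{i,n}$ to the universal abelian variety, which pulls $\vartheta$ back to $k^2\theta_x$, cf. \cite{Ha} and \cite{CGJZ}.

This has the following consequences on $\M^{rt}_{i,n}$. The class $\theta_x+c\lambda$ is semi-ample for $c>0$. If $x_j=1$, then $\theta_x$ is pulled back under forgetting the point $j$. On $\delta_S$ it is pulled back from the genus $i$ factor, where the node has weight $x_S$. Finally, $\theta_x^{i+1}=0$. Differentiating this polynomial identity along $\sum x_j=2i-2+n$, we get
\begin{equation}\label{eta}
\theta_x^i\,\eta_j=\theta_x^i\,\eta_k,\qquad\mbox{where }\ \eta_j=\frac{\partial\theta_x}{\partial x_j}=x_j\psi_j-\sum_{S\ni j}x_S\delta_S.
\end{equation}

Note that $q'(y)=(2i+y)p(y)$. We also put
$$Q(y)=\prod_{j=1}^{2i+1}(y+j)=(2i+1+y)q'(y)=(y+1)q'(y+1).$$

\begin{lemma}\label{deriv}
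Write $\partial_j=\partial/\partial y_j$. For $r=1,2,3$ respectively,
$$\partial_1\la1\ra=p(y_1),\qquad(\partial_1-\partial_2)\,x_0\la\psi_0\ra=q'(y_1)-q'(y_2),$$
$$(\partial_2-\partial_3)\,x_0y_1\la\psi_0\psi_1\ra=Q(y_1+y_2)-Q(y_2)-Q(y_1+y_3)+Q(y_3).$$
\end{lemma}

\begin{proof}
Apply $\partial/\partial x_{r-1}-\partial/\partial x_r$ to $\la\prod_{j\leq r-2}x_j\psi_j\ra$. This replaces $\theta_x^i/i!$ by $(\eta_{r-1}-\eta_r)\theta_x^{i-1}/(i-1)!$. A product of $|S|-1$ classes $\psi_j$ with $j\in S$ vanishes on $\delta_S$. Hence all the $\delta_S$ can be dropped, first from $\eta_{r-1}-\eta_r$ and then from $\theta_x$. The derivative equals
$$\frac{(2i)!}{|B_{2i}|}\int\lambda_i\lambda_{i-1}\,e^{\Theta_x/2}\,(x_{r-1}\psi_{r-1}-x_r\psi_r)\prod_{j\leq r-2}x_j\psi_j.$$
Inserting $e^{-\kappa/2}$ amounts to adding $k$ points with the class $\psi(1-e^{\psi/2})$ at each, dividing by $k!$ and summing over $k$, cf. \cite{KMZ}. At most one exponent is zero in each resulting monomial, so \eqref{faber} applies. The substitution $\psi^k\mapsto\zeta^{2k}/(2k-1)!!$ sends
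$$e^{x^2\psi/2}\mapsto\cosh x\zeta,\quad x\psi e^{x^2\psi/2}\mapsto\zeta\sinh x\zeta,\quad\psi(1-e^{\psi/2})\mapsto\zeta^2\Big(1-\frac{\sinh\zeta}{\zeta}\Big).$$
Put $\chi=2i+r-1=\sum x_j$. Then
$$\sum_k\frac{(\chi+k-1)!}{k!}\Big(1-\frac{\sinh\zeta}{\zeta}\Big)^k=(\chi-1)!\Big(\frac{\zeta}{\sinh\zeta}\Big)^\chi.$$
Taking the coefficient of $\zeta^{2(i+r-1)}$, we find that the derivative is
$$2^{1-2i}(\chi-1)!\Res_{\zeta=0}\frac{\sinh((x_{r-1}-x_r)\zeta)\prod_{j\leq r-2}\sinh(x_j\zeta)}{\sinh^\chi\zeta}\,d\zeta.$$
Expand the numerator into exponentials. Terms exchanged by $\zeta\mapsto-\zeta$ contribute equally. Using $e^{2\zeta}$ as a coordinate, we have
$$(\chi-1)!\Res_{\zeta=0}\frac{e^{(\chi+2y)\zeta}}{\sinh^\chi\zeta}\,d\zeta=2^{\chi-1}\prod_{j=1}^{\chi-1}(y+j).$$
The powers of $2$ cancel and the three formulae follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{numbers}]
At $y_1=-1$ the integrand of $\la1\ra$ is a pull-back, so $\la1\ra_{-1}=0$. Lemma~\ref{deriv} then gives the first formula. The two sides of the second formula have the same derivative $\partial_1-\partial_2$. They agree at $y_2=-1$, because $\la\psi_0\ra_{y_1,-1}=\la1\ra_{y_1}$ by the string equation. Hence they are equal.

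Now let $r=3$, and put
$$d(y)=\frac{p_2(Y)+q(y)+q(Y-1-y)}{x_0}.$$
For $\{j,k,l\}=\{1,2,3\}$, the first two formulae give
\begin{equation}\label{bdry}
\la\psi_0\delta_{\{j,k\}}\ra=d(y_l),\qquad\la\psi_0\delta_{\{0,j,k\}}\ra=p_1(y_l).
\end{equation}
All the other $\la\psi_0\delta_S\ra$ vanish for dimension reasons. Thus \eqref{eta} gives
$$x_0\la\psi_0^2\ra+y_1\la\psi_0\psi_1\ra=\Lambda(y_1)+\sum_{l=2,3}(Y-1-y_l)d(y_l).$$
Fix $Y$, and put $f(y)=x_0q(y)+\int_y^{Y-1-y}q$ and $A(y)=x_0(Y-1-y)d(y)-f(y)$. Then $A'(y)=-p_2(Y)-Q(y)-Q(Y-2-y)$, and the last identity becomes
\begin{equation}\label{four}
x_0^2\la\psi_0^2\ra-\sum_l f(y_l)=x_0\Lambda(y_1)-f(y_1)+A(y_2)+A(y_3)-x_0y_1\la\psi_0\psi_1\ra.
\end{equation}
By Lemma~\ref{deriv}, $\partial_2-\partial_3$ kills the right side. The left side is symmetric, so it depends only on $Y$. At $y_3=-1$ we have $\la\psi_0^2\ra=\la\psi_0\ra_{y_1,y_2}$, and the left side equals $x_0p_2(Y)-\int_{-1}^Yq=2p_3(Y)$.
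\end{proof}

We record the degrees of the other $\psi$-classes. Subtracting from \eqref{four} the same identity at $(0,y_1+y_2,y_3)$ gives
\begin{equation}\label{psi4}
y_1\la\psi_0\psi_1\ra=\int_0^{y_1}\Big(d(\tau)+p_1(\tau)+\frac{Q(y_2+\tau)+Q(y_3+\tau)}{x_0}\Big)d\tau.
\end{equation}
For $r=2$ we have
\begin{equation}\label{bdry3}
\la\delta_{\{1,2\}}\ra=p_1(Y),\quad\la\delta_{\{0,2\}}\ra=p_1(y_1),\quad\la\delta_{\{0,1\}}\ra=p_1(y_2),\quad\la\delta_{\{0,1,2\}}\ra=0.
\end{equation}
So \eqref{eta} reads $x_0\la\psi_0\ra+y_1\la\psi_1\ra=Yp_1(Y)+\Lambda(y_1)$. Differentiating in $y_1$ gives
\begin{equation}\label{psi3}
\la\psi_1\ra_{0,0}=p(1)+p_1(0).
\end{equation}

\section{Pole orders}

In this section we attach to a divisor a function on tropical curves, and we describe how this function behaves under restriction to the boundary.

Let $x$ be a weight vector on $\Mb_{i,n}$. A \emph{tropical curve} $G$ of type $(i;x)$ is a stable graph $\Gamma$ of genus $i$ with $n$ legs, together with edge lengths $L_e\geq0$. We identify $G$ with the curve obtained by contracting its edges of length zero. Put $\ell(G)=\sum L_e$. Let $v_j$ be the vertex carrying the leg $j$, and let $\chi(v)=2g(v)-2+n(v)$ for a vertex $v$ of genus $g(v)$ and valence $n(v)$.

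A \emph{flow} assigns a real number to every half-edge and the number $x_j$ to the leg $j$. The two halves of an edge $e$ get opposite numbers $\pm x_e$, and the numbers at a vertex $v$ add up to $\chi(v)$. Thus $v$ is a source of strength $\chi(v)$, and $x_j$ leaves through the leg $j$. A \emph{potential} for the flow is a function $h$ on the vertices such that
\begin{equation}\label{ohm}
h(v)-h(v')=x_eL_e\quad\mbox{whenever $e$ carries $x_e$ from $v$ to $v'$.}
\end{equation}
We call $h(v)$ the height of $v$. The \emph{energy} $E(G)$ is the minimum of $\sum x_e^2L_e$ over all flows.

We recall some elementary facts about electrical networks. A flow with a potential attains the minimum, and then $E(G)=\sum\chi(v)h(v)-\sum x_jh(v_j)$. If all lengths are positive, exactly one flow has a potential. We call it the \emph{current}, and it is rational if the lengths are. Currents are bounded independently of the lengths, so $E$ is continuous on the closed cone $L\geq0$. By a potential on $G$ we mean a potential for its current.

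Let $D$ be a divisor on $\Mb_{i,n}$ that is effective on $\M_{i,n}$. Its boundary coefficients may have any sign. Near a point of $\Mb_\Gamma=\prod_v\Mb_{g(v),n(v)}$, expand a local equation of $D$ as $\sum_kf_k\prod_e\zeta_e^{k_e}$ in the smoothing parameters $\zeta_e$ of the nodes of $\Gamma$. Define
$$\ord_G D=\min\Big\{\sum_e k_eL_e:\ f_k\neq0\Big\}.$$
This is the usual monomial valuation. It does not depend on the point or on the coordinates, and it is compatible with contracting edges of length zero. It is continuous, homogeneous and superadditive in $L$. We extend it by homogeneity to positive real multiples of divisors, and from now on $D$ may be such a multiple.

\begin{definition}
Fix a real number $m>0$. A divisor $D$ as above, together with \emph{exponents} $t_j\in\mathbb R$, is \emph{admissible} of type $(i;x)$ if $m\Theta_x-\sum t_j\psi_j-D$ is nef. Its \emph{pole order} at $G$ is
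$$\nu_D(G)=mE(G)-\ord_GD.$$
For a potential $h$ on $G$, define
$$N_D(G,h)=\nu_D(G)+\sum_j\frac{t_j}{x_j}h(v_j),\qquad\beta(D)=\sum_j\frac{t_j}{x_j}.$$
When we use $N_D$ or $\beta(D)$, a leg of weight zero is required to have exponent zero and is omitted from these sums.
\end{definition}

Since $\psi_j$ is nef, lowering an exponent preserves admissibility. We write $N_D(G)$ when the potential has been specified.

\begin{lemma}\label{restrict}
Let $D$ be admissible and let $G$ have positive rational lengths. There are numbers $t_e$ with $\nu_D(G)=\sum t_eL_e$, and for every vertex $v$ an admissible divisor $D_v$ on $\Mb_{g(v),n(v)}$, with the following properties. The weights of $D_v$ are given by the current. Its exponents are $t_j$ on the leg $j$ and $t_e$ on a half of $e$. If $G'$ is obtained from $G$ by replacing $v$ with a tropical curve $K$ and changing the old lengths to $L'_e\geq0$, then
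\begin{equation}\label{res}
\nu_D(G')\geq\nu_{D_v}(K)+\sum t_eL'_e+m\Big(E(G')-E(K)-\sum x_e^2L'_e\Big).
\end{equation}
\end{lemma}

\begin{proof}
After rescaling we may assume that $D$ is integral. Choose $k$ attaining the minimum in $\ord_GD$ and put $t_e=mx_e^2-k_e$. Since $L>0$, the vector $k$ is minimal among those with $f_k\neq0$. Therefore the coefficients $f_k$ glue to a non-zero rational section on $\Mb_\Gamma$, regular on the interior, of $\mathcal O(D)$ twisted by the $k_e$-th powers of the conormal bundles of the nodes. Let $D_v$ be its divisor on a general slice $\Mb_{g(v),n(v)}$.

The conormal bundle of a node is the sum of the two $\psi$-classes, and $\kappa$ restricts to $\kappa$. Hence the class whose nefness is required for $D_v$ is the restriction of the corresponding class for $D$. A monomial that occurs in the equation of $D_v$, multiplied by $\prod\zeta_e^{k_e}$, occurs in the equation of $D$. So $\ord_{G'}D\leq\ord_KD_v+\sum k_eL'_e$, which is \eqref{res}.
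\end{proof}

We call $D_v$ the \emph{restriction} of $D$ to $v$. Suppose that no edge of $G$ has current zero. By \eqref{ohm},
\begin{equation}\label{sum}
\beta(D)=\sum_v\beta(D_v),\qquad N_D(G,h)=\sum_v\beta(D_v)h(v).
\end{equation}
Now choose a potential $h$ on $K$ and new heights $h(v')$ for the vertices $v'\neq v$. Define $L'_e$ by \eqref{ohm}, using the old current, and suppose that $L'\geq0$. The currents of $G$ and $K$ then form a flow on $G'$ with potential $h$, so the last term of \eqref{res} vanishes. We obtain
\begin{equation}\label{insert}
N_{D_v}(K,h)+\sum_{v'\neq v}\beta(D_{v'})h(v')\leq N_D(G',h).
\end{equation}

\section{Moving curves}

In this section we derive inequalities for pole orders, first from actual curves and then from the classes of section 2.

A \emph{torsion curve} of type $(i;x)$ is a non-constant morphism from a smooth projective curve $B$ to $\Mb_{i,n}$, such that the generic fiber is smooth and $\xi_x$ is torsion on it. To produce such curves we use the following result of Andr\'e, Corvaja, Zannier and Gao.

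\begin{theorem}[{\cite[Proposition 2.1.1, Theorem 2.3.2]{ACZ}}]\label{betti}
Take a principally polarized abelian scheme of relative dimension $i$ over a smooth variety $Z$. Assume that it has no non-trivial endomorphism over any finite covering of $Z$, and that the image of $Z$ in $\mathcal A_i$ has dimension at least $i$. Then the Betti map of any non-torsion section is a submersion on a dense open set. In particular, the section is torsion at a dense set of points, near each of which the locus where it has that order has codimension $i$.
\end{theorem}

If $(i,n)\neq(0,3)$ and $n\geq1$, torsion curves are Zariski dense in $\Mb_{i,n}$. This is clear if $i=0$, or if $i=1$ and all $x_j=1$. In the other cases $\xi_x$ is not torsion, and the points where it becomes torsion are dense. For $i=1$ one sees this by moving a marked point, and for $i\geq2$ by Theorem~\ref{betti} on a level cover. The torsion locus has dimension at least $2i-3+n\geq1$ at each such point.

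Let $B$ be a torsion curve. For a boundary point $b\in B$, let $K_b$ be the dual graph of the fiber, with the vanishing orders of the smoothing parameters as lengths. Choose any potentials $h_b$ on the $K_b$. We denote the degree of a class on $B$ by the same letter as the class.

\begin{lemma}\label{torsion}
There is a number $c$ such that
$$x_j\psi_j+\sum_bh_b(v_j)=c\ \mbox{ for all }j,\qquad\kappa+\sum_b\sum_v\chi(v)h_b(v)=(2i-2+n)c.$$
If $D$ is admissible and does not contain $B$, then $\sum t_j\psi_j\leq\sum_b\nu_D(K_b)$. The inequality is strict if $B$ meets $D$ in $\M_{i,n}$.
\end{lemma}

\begin{proof}
The minimal resolution of the total space subdivides the edges of $K_b$ into unit segments. Extend $h_b$ linearly along the edges, and let $V$ be the vertical divisor with these coefficients. By \eqref{ohm}, the divisor $F=\omega+\sum(1-x_j)P_j+V$ has degree zero on every fiber component, where $\omega$ is the relative dualizing class. It is torsion on the generic fiber, so it is numerically a multiple $c$ of a fiber. Intersecting $F$ with $P_j$ and with $\omega+\sum P_j$ gives the two identities. Moreover,
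\begin{equation}\label{square}
F^2=-\Theta_x+\sum_bE(K_b),
\end{equation}
so $\Theta_x=\sum E(K_b)$. The local intersection number of $B$ and $D$ at $b$ is at least $\ord_{K_b}D$. Since $B\cdot D\leq m\Theta_x-\sum t_j\psi_j$, the inequality follows.
\end{proof}

Suppose that $D$ remains admissible when the exponents are raised by numbers $w_j\geq0$. One can always take $w_j=0$. Substituting the first identity of Lemma~\ref{torsion} into the inequality gives
\begin{equation}\label{move}
c\,\beta(D)+\sum_jw_j\psi_j\leq\sum_bN_D(K_b,h_b).
\end{equation}

Let us apply this to modular curves. Let $\mu$ be the probability measure $6s(1-s)\,ds$ on $(0,1)$. For rational $a>0$, consider the type $(1;1+a,1-a)$. Let $C_s$ consist of a rational vertex at height $0$ carrying the leg of weight $1+a$, a rational vertex at height $1$ carrying the other leg, and two edges between them with currents $as$ and $a(1-s)$.

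\begin{lemma}\label{modular}
If $D$ is admissible of type $(1;1+a,1-a)$, then
$$(1+a)\beta(D)\leq2a\int N_D(C_s)\,d\mu.$$
\end{lemma}

\begin{proof}
For a large prime $k$, let $B$ cover the modular curve on which $P_1-P_2$ has order $k$. It is a torsion curve not contained in $D$. The two sections are disjoint, so $\psi_1=\psi_2=\lambda$. The $K_b$ are circles of total length $12\lambda$. On the Tate curve, $k$ of the $k^2-1$ points of order $k$ lie at each fraction $j/k\neq0$ of the circle. So the relative position of the two legs, weighted by length, becomes uniformly distributed as $k\to\infty$. The circle of length one with relative position $s$ is $as(1-s)C_s$. In \eqref{move} we have $c=(1+a)\lambda$. Divide by $\lambda$ and let $k\to\infty$, using the continuity of $\nu_D$ on the closed cone.
\end{proof}

Next take the type $(i;x_0,-y_1,\ldots,-y_r)$ with $i\geq2$, $r\in\{2,3\}$ and $y_j\geq0$. Let $U_{jk}$ be the graph of $\delta_{\{j,k\}}$, with the genus $i$ vertex at height $0$ and the rational vertex at height $1$. For $1\leq l\leq r$, consider the graph of $\delta_S$, where $S$ consists of all points except $l$. Let $D_l$ be the restriction of $D$ to its genus $i$ vertex. It has type $(i;2i+y_l,-y_l)$.

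\begin{lemma}\label{hodge}
Let $D$ and $w_j$ be as in \eqref{move}, with $w_0=0$. For $r=2$,
$$x_0\la\psi_0\ra\beta(D)+\sum_lw_l\la\psi_l\ra\leq Yp_1(Y)N_D(U_{12})+\sum_l\Lambda(y_l)\beta(D_l).$$
For $r=3$, with $\{j,k,l\}=\{1,2,3\}$,
$$x_0\la\psi_0^2\ra\beta(D)+\sum_lw_l\la\psi_0\psi_l\ra\leq\sum_l\Big((Y-1-y_l)d(y_l)N_D(U_{jk})+\Lambda(y_l)\beta(D_l)\Big).$$
\end{lemma}

\begin{proof}
Define a curve class $\gamma$ by $\gamma\cdot Z=\la\psi_0^{r-2}Z\ra$. Let $Z$ be a prime divisor that meets the interior. On $\M^{rt}$, the classes $\theta_x$ and $\psi_0$ are limits of semi-ample classes, so $\theta_x^i\psi_0^{r-2}Z$ is a limit of effective cycles. The Hodge bundle is nef, hence $\lambda_i\lambda_{i-1}$ is non-negative on their closures by the Fulton--Lazarsfeld theorem, cf. \cite[8.3]{L}. Thus $\gamma\cdot Z\geq0$. In particular $\gamma$ is non-negative on ample classes, and so on nef classes.

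Since $\theta_x^{i+1}=0$, we have $\gamma\cdot\Theta_x=\sum x_S^2\,\gamma\cdot\delta_S$. The other boundary divisors have degree zero on $\gamma$. Let $K_S$ be the graph of $\delta_S$ with length $\gamma\cdot\delta_S$, which is non-negative by \eqref{bdry} and \eqref{bdry3}. Then $\sum t_j\,\gamma\cdot\psi_j\leq\sum_S\nu_D(K_S)$. Normalize the potentials by $h(v_0)=0$. By \eqref{eta}, the first identity of Lemma~\ref{torsion} holds with $c=x_0\,\gamma\cdot\psi_0$. Hence \eqref{move} holds for $\gamma$. The upper vertex of $K_S$ has height $|x_S|\,\gamma\cdot\delta_S$, and we conclude by \eqref{sum}.
\end{proof}

Now consider the type $(g;2g-1)$. Call the vertex carrying the leg the \emph{root} and put it at height $0$, so that $E=\sum\chi(v)h(v)$. A \emph{tripod} $T(L_1,L_2,L_3)$ consists of a root of genus $g-2$ joined by three edges to a rational vertex. We allow zero lengths. The tripod $O=T(1,0,0)$ is a root of genus $g-1$ with a loop of length one. The next result says that tripods control all pole orders.

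\begin{proposition}\label{crude}
Let $D$ be admissible of type $(g;2g-1)$ with exponent $0$, and let $M\geq0$. If $\nu_D\leq M(\ell+12E)$ on all tripods, then the same holds on all tropical curves.
\end{proposition}

\begin{proof}
By continuity we may assume that $G$ has positive rational lengths. Every vertex other than the root has a strictly lower neighbor, since it is a source. We use induction on the size of $G$, defined as the sum of $\chi(v)$ over the vertices of positive height.

For $\tau\geq0$, let $S$ be a connected component of the subgraph spanned by the vertices of height $>\tau$. Give each edge $e$ leaving $S$ the length $1/|x_e|$, and contract all other edges. Both $S$ and its complement are connected, so the result is a \emph{star}: a root joined by some edges to one vertex at height $1$. The length vector of $G$ is the integral over $\tau$ of the sum of these stars, plus $L_eO$ for every edge $e$ of current zero. Indeed, such an edge is non-separating. The current of $G$ has a potential on each summand, so $E$ is additive in this decomposition. Since $\ord$ is superadditive, it suffices to treat stars.

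Let $G$ be a star that is not a tripod, with upper vertex $v$. Then $\nu_D(G)=\beta(D_v)$. Choose a torsion curve in $\Mb_{g(v),n(v)}$ not contained in $D_v$, and normalize the potentials by $\min h_b=0$. Lemma~\ref{torsion} shows that $c>0$. Insert $K_b$ at $v$ to get a curve $G_b$ of smaller size. By \eqref{move}, \eqref{insert} and induction,
$$c\,\nu_D(G)\leq\sum_b\nu_D(G_b)\leq M\sum_b\big(\ell(G_b)+12E(G_b)\big).$$
The identities of Lemma~\ref{torsion} give
$$\sum_b\ell(G_b)=c\,\ell(G)+\delta-\sum\psi_j=c\,\ell(G)+12\lambda-\kappa,\qquad\sum_bE(G_b)=cE(G)-\kappa.$$
It remains to see that $12\lambda\leq13\kappa$. In fact $\kappa-\lambda$ is nef. This is clear in genus zero and on $\Mb_{1,1}$. On $\Mb_i$ it is the Cornalba--Harris theorem that $11\lambda-\delta$ is nef \cite{CH}. Adding a marked point adds a nef class $\psi_j$.
\end{proof}

\section{The effective cone}

In this section we show that no poles occur in large genus, and we deduce Theorem~\ref{cone}. Put $z=\log g$. The symbols $o$, $O$ and $\sim$ refer to $g\to\infty$ and are uniform in all other data.

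Suppose $g/2\leq i\leq g$. The function $p'/p=\sum_j1/(y+j)$ is decreasing on $(-1,\infty)$ and equals $z+O(\log z)$ on $[-1/2,2z]$. Hence for $0\leq y'\leq y\leq2z$ and $k\leq3$,
\begin{equation}\label{asym}
p_k(y)\sim\frac{p(y)}{z^k},\quad q(y)\sim\Lambda(y)\sim\frac{(y+1)p(y+1)}{z},\quad p(y')\leq e^{-(y-y')z/2}p(y).
\end{equation}
Here we used $(2i+y)p(y)=(y+1)p(y+1)$. Note also that $0\leq q\leq\Lambda$.

\begin{definition}
Let $u\geq0$. An admissible divisor $D$ is \emph{$u$-bounded} if
$$N_D(K,h)\leq\ell(K)+12\sum_v\chi(v)h(v)+u\max h$$
for every tropical curve $K$ and every potential $h\geq0$ on $K$.
\end{definition}

In the setting of Lemma~\ref{hodge}, if $D$ is $u$-bounded then each $D_l$ is $(u+1)$-bounded. To see this, apply \eqref{insert} with the rational vertex at height $0$. The connecting edge has current $2i+y_l\geq1$, hence length at most $\max h$.

Let $D$ be $u$-bounded of type $(i;2i+y,-y)$ with $y\geq0$. The curve without edges shows that $\beta(D)\leq24i+u$. We need to replace $i$ by $\log i$ in this bound. Put $a=y+1$. Let $K_s$ consist of a vertex of genus $i-1$ at height $0$ carrying the first leg, a rational vertex at height $1$ carrying the second leg, and two edges with currents $as$ and $a(1-s)$. Put $\Sigma(s)=N_D(K_s)$ and $\Sigma^+=\max(\Sigma,0)$. Then
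\begin{equation}\label{sigma}
\Sigma(s)\leq u+12+\frac1{as(1-s)},\qquad\int\Sigma^+d\mu\leq u+18.
\end{equation}

\begin{lemma}\label{descent}
If $g$ is large, $i\in\{g-2,g-1\}$ and $0\leq y\leq1$, then
$$\beta(D)\leq(1+o(1))(yz+1)\int\Sigma^+d\mu+u+z^{1/2}.$$
\end{lemma}

\begin{proof}
Put $n_0=\lceil z\rceil$ and $W_n=24g\cdot3^{-n}$. For $0\leq n\leq n_0$, consider all $u$-bounded divisors of type $(i;2i+y,-y)$ with $g/2+n\leq i\leq g$ and $0\leq y\leq n_0+1-n$, for all $u$. We prove by induction on $n$ that
\begin{equation}\label{weak}
\beta(D)\leq z^3(u+1)+W_n,
\end{equation}
and that for $n\geq1$,
\begin{equation}\label{strong}
\beta(D)\leq(1+o(1))(yz+1)\int\Sigma^+d\mu+u+O(z^{1/3})+W_n.
\end{equation}
The error terms will not depend on $n$. We have seen \eqref{weak} for $n=0$. By \eqref{sigma}, \eqref{strong} implies \eqref{weak}. For $n=n_0$, \eqref{strong} implies the lemma. So assume \eqref{weak} for $n-1$. In proving \eqref{strong} we may assume that $\beta=\beta(D)>0$.

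Let $J$ be obtained from $K_s$ by moving the cycle into the upper vertex. That is, $J$ has a vertex of genus $i-1$ at height $0$, a vertex of genus one at height $1$ carrying the second leg, and one edge of current $Y=y+2$. The upper vertex has type $(1;1+a,1-a)$, and inserting $C_s$ there gives $K_s$. By Lemma~\ref{modular}, \eqref{sum} and \eqref{insert},
\begin{equation}\label{bead}
YN_D(J)\leq2a\int\Sigma\,d\mu.
\end{equation}

Let $I$ be the interval of those $s$ for which $y_1=as$ and $y_2=a(1-s)$ are both at least $z^{-2/3}$. Take a rational $s\in I$, and let $D'$ be the restriction of $D$ to the lower vertex of $K_s$. By \eqref{sum} and \eqref{insert},
$$\beta(D')=\beta-\Sigma(s),\qquad N_{D'}(U_{12})\leq N_D(J)-\Sigma(s).$$
Applying \eqref{insert} with the rational vertex at height $\max h$ shows that $D'$ is bounded with constant $u+12+1/y_1+1/y_2-\Sigma(s)$. This constant is non-negative by \eqref{sigma}. Put $V=u+z$, so that $V\geq\Sigma(s)$. The induction hypothesis gives
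$$\beta(D'_l)\leq z^3(V-\Sigma(s))+W_{n-1},\qquad l=1,2.$$

Now apply Lemma~\ref{hodge} to $D'$, with the polynomials of genus $i-1$. Since $y_1+1=Y-y_2$, \eqref{asym} gives $\Lambda(y_1)\leq z^{-5}p_2(Y)$, and likewise for $y_2$. By Theorem~\ref{numbers}, the ratio $x_0\la\psi_0\ra/p_2(Y)$ lies between $1$ and $1+2z^{-5}$. Put $R=Yp_1(Y)/p_2(Y)\sim Yz$. Dividing the inequality of Lemma~\ref{hodge} by $p_2(Y)$, we get
$$\beta\leq R\,N_D(J)-(R-1+2z^{-2})\Sigma(s)+3z^{-2}V+2z^{-5}W_{n-1}.$$
By continuity this holds for all $s\in I$. Integrate over $I$ and use \eqref{bead}. With $R'=2aR/Y\sim2az$, the result is
\begin{align*}
\mu(I)\beta\leq{}&\big(\mu(I)R'-R+1-2z^{-2}\big)\int_I\Sigma\,d\mu+\mu(I)R'\int_{I^c}\Sigma\,d\mu\\
&+3z^{-2}V+2z^{-5}W_{n-1}.
\end{align*}
We have $\mu(I^c)\leq6z^{-4/3}/a^2$, so $R'\mu(I^c)=o(1)$. Also $R'-R=yR/Y\geq0$. Hence the coefficient of $\int_I\Sigma\,d\mu$ is non-negative and at most $(1+o(1))(yz+1)$. By \eqref{sigma},
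$$\int_{I^c}\Sigma\,d\mu\leq(u+12)\mu(I^c)+12z^{-2/3}/a^2,$$
so the second term is at most $o(1)u+O(z^{1/3})$. This proves \eqref{strong}.
\end{proof}

We can now run the maximum principle.

\begin{proposition}\label{koecher}
If $g$ is large and $D$ is admissible of type $(g;2g-1)$ with exponent $0$, then $\nu_D\leq0$ on all tropical curves.
\end{proposition}

\begin{proof}
Write $\nu=\nu_D$. Fix $\epsilon=10^{-8}$, and put
$$w(y)=\min\big(1,\sqrt{\epsilon/y}\,\big),\qquad\varphi(y)=w(y)/y.$$
Then $0\leq1/y-\varphi(y)\leq1/\epsilon$. Since $w(as)\leq w(a)/\sqrt s$, we also have
\begin{equation}\label{avg}
\int\varphi(as)\,d\mu\leq\frac{8w(a)}{a}.
\end{equation}
A tripod with positive lengths has currents $y_j=E/L_j$, with $y_1+y_2+y_3=1$. Define
$$\rho=E+\sum_jw(y_j)L_j=E\Big(1+\sum_j\varphi(y_j)\Big).$$
Then $\ell-3E/\epsilon\leq\rho\leq\ell+E$. On tripods with a zero length we have $E=0$, and $\rho$ extends continuously by $\rho=\ell$. So $\nu/\rho$ attains a maximum on the non-zero tripods. By Proposition~\ref{crude} with $M=0$, it suffices to show that this maximum is not positive.

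Suppose that it is. After rescaling $D$ and $m$, the maximum is $1$. By Proposition~\ref{crude}, $\nu\leq\ell+12E$ everywhere, so $D$ is $0$-bounded. On tripods with a zero length, $\nu\leq\nu(O)\ell$. Hence either $\nu(O)=1$, or $\nu=\rho$ at a tripod with positive lengths.

\emph{Step 1: the loop.} Suppose $\nu(O)=1$. The restriction of $D$ to the vertex of $O$ has type $(g-1;2g-1,0,0)$ and exponents $(0,1,1)$. Let $D'$ be the same divisor with exponents $(0,0,0)$. Given $K$, insert $\tau K$ at the vertex to get $G_\tau$, keeping the old edge of length one. A flow $f$ in that edge has energy $f^2$ and lowers the energy on $\tau K$ by $O(\tau|f|)$. So $E(G_\tau)=\tau E(K)+O(\tau^2)$ as $\tau\to0$, where the constants in these two estimates depend on $K$. Combining \eqref{res} with $\nu\leq\ell+12E$ and letting $\tau\to0$, we get $\nu_{D'}(K)\leq\ell(K)+12E(K)$. Thus $D'$ is $0$-bounded.

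Apply Lemma~\ref{hodge} to $D'$ with $w_1=w_2=1$. Here $Y=1$ and $\beta(D')=0$. We have $N_{D'}(U_{12})\leq13$, and $\beta(D'_l)\leq2z^{1/2}$ by Lemma~\ref{descent} with $y=0$. Using \eqref{psi3}, we obtain
$$2p(1)\leq13p_1(1)+4z^{1/2}\Lambda(0).$$
By \eqref{asym} the right side is $O(z^{-1/2})p(1)$, a contradiction.

\emph{Step 2: an inequality at a tripod.} In the remaining case, we can choose a tripod $T$ of height $1$, with positive rational currents $y_1,y_2,y_3$, such that
$$\nu(T)=1-\sigma+\sum_j\varphi(y_j),\qquad0\leq\sigma\leq1/g.$$
Restrict $D$ to the root of $T$, and lower the exponent of the edge $j$ by $w(y_j)$. Call the result $D'$. It has type $(g-2;2g-1,-y_1,-y_2,-y_3)$, so $Y=3$. By \eqref{sum}, $\beta(D')=\sigma-1$. Lowering the exponents adds $\sum\varphi(y_j)h(v_j)$ to $N$. For $0\leq h\leq1$, \eqref{insert} with the rational vertex at height $1$ therefore gives
$$N_{D'}(K,h)\leq\ell(K)+12\sum_v\chi(v)h(v)+12+\sum_j(1-h(v_j))\Big(\frac1{y_j}-\varphi(y_j)\Big).$$
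So $D'$ is $(12+3/\epsilon)$-bounded.

Let $\{j,k,l\}=\{1,2,3\}$. Inserting $U_{jk}$ at the root of $T$ gives a star $J_l$ whose upper vertex has type $(1;2-y_l,y_l)$. Put $a=1-y_l$. Inserting $C_s$ at that vertex gives the tripod of height $1$ with currents $y_l$, $as$ and $a(1-s)$. By Lemma~\ref{modular}, the bound $\nu\leq\rho$ and \eqref{avg},
$$(2-y_l)\nu(J_l)\leq2(1-y_l)(1+\varphi(y_l))+32w(1-y_l).$$
By \eqref{insert}, $N_{D'}(U_{jk})\leq\nu(J_l)-1-\varphi(y_l)+\sigma$. Hence
$$(2-y_l)N_{D'}(U_{jk})\leq-y_l+32w(1-y_l)+2\sigma.$$

Put $d_0=p_2(3)/x_0$, and let $\bar d(y)$ be the average of $d$ over $[0,y]$. Since $q$ is convex, $d$ and $\bar d$ are decreasing on $[0,1]$, and $\bar d\geq d\geq d_0$ there. Theorem~\ref{numbers}, \eqref{psi4} and \eqref{asym} give
$$x_0\la\psi_0^2\ra\leq\sum_l\big(\Lambda(y_l)+o(1)d(y_l)\big),$$
$$\la\psi_0\psi_j\ra\geq\bar d(y_j)+(1-o(1))z\big(\Lambda(y_k)+\Lambda(y_l)\big).$$
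Apply Lemma~\ref{hodge} to $D'$ with $w_l=w(y_l)$. We have $\sum y_ld(y_l)\geq d_0$, and $w\geq10^{-4}$ on $(0,1]$. So for large $g$,
\begin{multline}\label{final}
d_0+\sum_lw_l\bar d(y_l)+(1-o(1))z\sum_l(w_j+w_k)\Lambda(y_l)\\
\leq33\sum_lw(1-y_l)d(y_l)+\sum_l\Lambda(y_l)\big(1+\beta(D'_l)\big).
\end{multline}
We will show that \eqref{final} is false.

\emph{Step 3: the first sum on the right.} By \eqref{asym}, $d(y)\sim d_0$ for $\epsilon\leq y\leq1$. Moreover $\int_0^{0.01}q(2-\tau)\,d\tau\sim3p_2(3)$, so $\bar d(y)\geq200d_0$ for $y\leq0.01$. There are three possibilities for the term $33w(1-y_l)d(y_l)$.

If $y_l\leq\epsilon$, then $w_l=1$ and $w(1-y_l)\leq10^{-3}$. The term is at most $\frac13w_l\bar d(y_l)$.

If $\epsilon<y_l\leq0.99$, then again $w(1-y_l)\leq10^{-3}$. The term is at most $d_0/10$.

If $y_l>0.99$, which happens for at most one $l$, then $y_j\leq1-y_l<0.01$. The term is at most $34w_jd_0\leq\frac13w_j\bar d(y_j)$.

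Therefore the first sum is at most $\frac3{10}d_0+\frac23\sum w_l\bar d(y_l)$.

\emph{Step 4: the second sum on the right.} Suppose first that $y_l\leq1-\epsilon$. By Lemma~\ref{descent} and \eqref{sigma}, $\beta(D'_l)\leq O(z)$. By \eqref{asym}, $d_0\sim p(2)/(3z^2)$ and $\Lambda(y_l)\leq e^{-\epsilon z/2}p(2)$. So the term of index $l$ is at most $o(d_0)$.

Suppose now that $y_l>1-\epsilon$, so that $w_j=w_k=1$. Put $a=1+y_l$. Let $F_s$ be the star with a rational upper vertex and four edges of currents $y_j$, $y_k$, $as$ and $a(1-s)$. Two applications of \eqref{insert} show that the function $\Sigma$ of $D'_l$ satisfies
$$\Sigma(s)\leq\nu(F_s)-\nu(T)+\varphi(y_l).$$
Let $s$ be rational and call the four currents $c_1,\ldots,c_4$. Their sum is $2$. We bound $\nu(F_s)$ using the torsion curve $\Mb_{0,4}$ at the upper vertex. For each of the three partitions of the edges into pairs, choose a pair $S$ with $h_S=1-\sum_{e\in S}c_e\geq0$. Put the vertex carrying $S$ at height $h_S$ and the other vertex at height $0$. Inserting this graph in $F_s$ gives a tripod on which
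$$\rho\leq h_S+1+h_S\sum_{e\in S}\varphi(c_e).$$
Lemma~\ref{torsion} gives $c=c_e+\sum_{S\ni e}h_S$ for each $e$, so $\sum h_S=2c-1$. By \eqref{move} and \eqref{insert},
$$c\,\nu(F_s)\leq2c+2+\sum_e(c-c_e)\varphi(c_e)\leq2c+c\sum_e\varphi(c_e).$$
The last step uses $\sum w(c_e)\geq w_j+w_k=2$. It follows that
$$\Sigma(s)\leq1+\sigma+\varphi(as)+\varphi(a(1-s)),$$
for all $s$ by continuity. By \eqref{avg}, $\int\Sigma^+d\mu\leq1.01$. Lemma~\ref{descent} now gives $1+\beta(D'_l)\leq1.1z$. This is less than the coefficient $(2-o(1))z$ of $\Lambda(y_l)$ on the left of \eqref{final}.

By steps 3 and 4, the left side of \eqref{final} exceeds the right side by at least $(\frac7{10}-o(1))d_0$. This contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cone}]
The morphism from $\M_{g,1}$ to the universal abelian variety defined by $\xi=K_C-(2g-2)P$ is quasi-finite. It pulls the ample class $\vartheta+c\lambda$, $c>0$, back to $2g(g-1)\psi-(6-c)\lambda$. Hence (iii) implies (ii). Clearly (ii) implies (i).

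Assume (i). Restricting to a general fiber of $\pi$ shows that $a>0$. Suppose that $g(g-1)b\geq3a$. After passing to a multiple, take an effective divisor of class $a\psi-b\lambda$ on $\M_{g,1}$, and put $m=a/(4g(g-1))$. Passing to a further multiple and adding boundary divisors to its closure, we get a divisor $D$ on $\Mb_{g,1}$ with
$$m\Theta_{2g-1}-D=\Big(b-\frac{3a}{g(g-1)}\Big)\lambda.$$
This class is nef, so $D$ is admissible with exponent $0$. By Proposition~\ref{koecher}, $\nu_D\leq0$.

Since $a>0$, some component $Z$ of $D$ dominates $\M_g$. The locus where $k\xi=0$ is a projectivized stratum of $k$-differentials with one zero. It has dimension at most $2g-1<3g-3$, cf. \cite{BCGGM}. So $\xi$ is not torsion on $Z$. Apply Theorem~\ref{betti} to a smooth open subset of a level cover of $Z$. We find a point of $Z$ in $\M_{g,1}$, on no other component of $D$, near which $Z\cap\{k\xi=0\}$ has dimension $2g-3$ for some $k$. The locus $\{k\xi=0\}$ has dimension at least $2g-2$ at this point. Hence some torsion curve passes through the point and is not contained in $D$. For this curve Lemma~\ref{torsion} gives $0<\sum\nu_D(K_b)$, a contradiction. Thus (i) implies (iii).

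Finally, $\lambda$ is effective and is trivial on the fibers of $\pi$. The class $-\lambda$ is not effective, because a complete curve passes through a general point of $\M_g$, cf. \cite{HM}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{multi}]
A divisor that dominates $\M_g$ has $a>0$, so it is ample. If the ring were finitely generated, the effective cone would be spanned by finitely many classes. It would then contain its boundary class $g(g-1)\psi-3\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{facet}]
The inequality follows by restriction to $\M_{g,1}$. Identity \eqref{square} holds for every curve that meets the interior, and $F^2\leq0$ by the Hodge index theorem. So $\Theta_{2g-1}$ is non-negative on all such curves, and it is pseudo-effective by \cite{BDPP}. The classes $\Theta_{2g-1},\delta_0,\ldots,\delta_{g-1}$ span the hyperplane $g(g-1)b=3a$.
\end{proof}

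The constant $g_0$ given by the proof is computable but extremely large, since we made no attempt to optimize $\epsilon$. The argument says nothing about small genus.

\begin{question}
What is the least $g_0$ for which Theorem~\ref{cone} holds, and what is the effective cone of $\M_{g,1}$ for $g<g_0$?
\end{question}

\begin{thebibliography}{BCGGM}

\bibitem[ACZ]{ACZ} Y. Andr\'e, P. Corvaja and U. Zannier, The Betti map associated to a section of an abelian scheme, with an appendix by Z. Gao, Invent. Math. 222 (2020).

\bibitem[AC]{AC} E. Arbarello and M. Cornalba, The Picard groups of the moduli spaces of curves, Topology 26 (1987).

\bibitem[BCGGM]{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky and M. M\"oller, Strata of $k$-differentials, Algebr. Geom. 6 (2019).

\bibitem[BG]{BG} B. Bakker and S. Grushevsky, The asymptotic slopes of $\overline{\mathcal M}_g$ and $\overline{\mathcal A}_g$, arXiv:2612.02343.

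\bibitem[BRS]{BRS} X. Blot, P. Rossi and A. Sauvaget, Meromorphic differentials and twisted DR hierarchies for the Hodge CohFT, arXiv:2508.09899.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).

\bibitem[BS]{BS} A. Buryak and S. Shadrin, A new proof of Faber's intersection number conjecture, Adv. Math. 228 (2011).

\bibitem[BSSZ]{BSSZ} A. Buryak, S. Shadrin, L. Spitz and D. Zvonkine, Integrals of $\psi$-classes over double ramification cycles, Amer. J. Math. 137 (2015).

\bibitem[Ch]{Ch} D. Chen, An extremal effective survey about extremal effective cycles in moduli spaces of curves, arXiv:1711.00538.

\bibitem[CGJZ]{CGJZ} E. Clader, S. Grushevsky, F. Janda and D. Zakharov, Powers of the theta divisor and relations in the tautological ring, Int. Math. Res. Not. (2018).

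\bibitem[CH]{CH} M. Cornalba and J. Harris, Divisor classes associated to families of stable varieties, with applications to the moduli space of curves, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem[CSS]{CSS} M. Costantini, A. Sauvaget and J. Schmitt, Integrals of $\psi$-classes on twisted double ramification cycles and spaces of differentials, arXiv:2112.04238.

\bibitem[Cu]{Cu} F. Cukierman, Families of Weierstrass points, Duke Math. J. 58 (1989).

\bibitem[DM]{DM} C. Deninger and J. Murre, Motivic decomposition of abelian schemes and the Fourier transform, J. Reine Angew. Math. 422 (1991).

\bibitem[Fab]{Fab} C. Faber, A conjectural description of the tautological ring of the moduli space of curves, in Moduli of curves and abelian varieties, Aspects Math. E33, Vieweg, 1999.

\bibitem[Far]{Far} G. Farkas, Syzygies of curves and the effective cone of $\overline{\mathcal M}_g$, Duke Math. J. 135 (2006).

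\bibitem[GP]{GP} E. Getzler and R. Pandharipande, Virasoro constraints and the Chern classes of the Hodge bundle, Nuclear Phys. B 530 (1998).

\bibitem[Ha]{Ha} R. Hain, Normal functions and the geometry of moduli spaces of curves, in Handbook of moduli, Vol. I, International Press, 2013.

\bibitem[HM]{HM} J. Harris and I. Morrison, Moduli of curves, Graduate Texts in Mathematics 187, Springer, 1998.

\bibitem[KMZ]{KMZ} R. Kaufmann, Yu. Manin and D. Zagier, Higher Weil--Petersson volumes of moduli spaces of stable $n$-pointed curves, Comm. Math. Phys. 181 (1996).

\bibitem[L]{L} R. Lazarsfeld, Positivity in algebraic geometry II, Springer, 2004.

\bibitem[Mu]{Mu} S. Mullane, Effective divisors in $\overline{\mathcal M}_{g,n}$ from abelian differentials, arXiv:1611.08008.

\bibitem[P]{P} R. Pandharipande, Descendent bounds for effective divisors on $\overline M_g$, J. Algebraic Geom. 21 (2012).

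\bibitem[Z]{Z} S. Zhang, Admissible pairing on a curve, Invent. Math. 112 (1993).

\end{thebibliography}

\end{document}
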